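\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sS}{\mathcal S}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{thmA}{Theorem A}
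\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\title[Rigid double Kodaira fibrations]{Rigid double Kodaira fibrations of prescribed slope over a curve of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The largest slope $c_1^2/c_2$ of a Kodaira fibration in the literature is $2+2/3$. We exhibit a curve $B$ of genus two such that every rational number in $(2,2+5/6]$ is the slope of a rigid surface with two Kodaira fibrations over $B$. All these slopes also occur in every base genus, and in every fibre genus $g\ge79$. In the opposite direction we bound the slope of a double \'etale Kodaira fibration in terms of its number of moduli, and find that a slope above $2+2/3$ forces rigidity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Kodaira \cite{Ko} and Atiyah \cite{At} discovered that a smooth family of curves over a compact curve can have a total space of positive signature.

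\begin{df}
A \emph{Kodaira fibration} is a holomorphic submersion with connected fibres from a compact complex surface $S$ to a curve, which is not a holomorphic fibre bundle. Its \emph{slope} is $\nu(S)=c_1^2(S)/c_2(S)$.

A finite map $S\to B_1\times B_2$ is a \emph{double Kodaira fibration} if both its components are Kodaira fibrations. It is \emph{double \'etale} if, moreover, its branch curve is \'etale over both $B_i$.
\end{df}

The slope is a rational number greater than $2$. Liu \cite{Liu} proved that it is less than $3$, and recently Lin \cite{Lin} and Ho and Yeung \cite{HY} showed that it is bounded away from $3$. The record, $8/3$, is due to Catanese and Rollenske \cite[Theorem A]{CR}, whose example is double \'etale and rigid.

Their \emph{tautological construction} replaces one of the base curves by an \'etale cover, whose degree was later studied by Lee, L\"onne and Rollenske \cite{LLR}. Kodaira fibrations over a base of the least possible genus, namely two, go back to Bryan and Donagi \cite{BD}. Causin and Polizzi \cite{CP} can prescribe the same curve as the base of both fibrations, but their surfaces are branched over the diagonal and have slope below $2.35$.

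Our main result raises the record and, at the same time, prescribes the slope and both base curves. We call $S$ \emph{rigid} if $H^1(S,T_S)=0$.

\begin{thmA}
Let $B$ be the curve of genus two $y^2=x^6+6x^3-3$. For every rational number $\nu$ with
\[2<\nu\le 17/6=2.833\dots\]
there is a rigid double Kodaira fibration $S\to B\times B$ of slope $\nu$. Its branch curve does not depend on $\nu$. Moreover, for every $b\geq2$ there is a rigid Kodaira fibration of slope $\nu$ over a curve of genus $b$.
\end{thmA}

The usual way of lowering a slope is a ramified base change. It cannot be used here, since it enlarges the base and creates moduli. Our proof has three steps. We first find, by means of a Hecke correspondence, a configuration of $15$ disjoint graphs of \'etale maps to a curve of genus $4$. We then cut this configuration into small pieces of equal size in a congruence cover, and keep a prescribed fraction of them. Finally we use a version of the tautological construction which changes neither base.

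The same configuration lets us prescribe the genus of the fibre instead.

\begin{thmB}
Let $g=25$ or $g\ge79$. Every rational $\nu\in(2,17/6]$ is the slope of a Kodaira fibration with fibres of genus $g$. For $\nu=17/6$ it can be chosen double \'etale and rigid.
\end{thmB}

The value $8/3$ reappears as a bound as soon as one asks for moduli.

\begin{thmC}
Let $S$ be a double \'etale Kodaira fibration with $\mu=h^1(S,T_S)\geq1$. Then
\[\nu(S)\le 2+\max_{r\ge2}\frac{1-1/r^2}{2\mu/3+1-1/r}\le\frac83 ,\]
where $r$ runs over the integers. The first bound is attained for every positive $\mu$ divisible by $3$.
\end{thmC}

In \cite[\S5.1]{CR} it is asked whether a curve of genus $b\ge2$ can have more than $3(b-1)$ automorphisms with disjoint graphs, and the problem is reduced to eight ramification types. Our proof of Theorem C disposes of four of them (Corollary \ref{four}). We do not settle the other four. Nor do we prove an upper bound for the slope of arbitrary Kodaira fibrations, or prescribe the base genus and the fibre genus simultaneously.

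\section{General set-up}

Let $\Lambda$ be a subgroup of finite index in a product of two torsion-free cocompact Fuchsian groups. Let $\Gamma_1,\Gamma_2$ be its projections, and put $N=\{\delta:(1,\delta)\in\Lambda\}$. The surface $X=\Lambda\backslash(\HH\times\HH)$ is a bundle with connected fibres over each of the curves $B_i=\Gamma_i\backslash\HH$. Its fibre over $B_1$ is $F=N\backslash\HH$.

\begin{df}
A \emph{packing} for $\Lambda$ is a non-empty set $\Sigma\subset\PSL_2(\R)$ such that
\begin{enumerate}
\item $\delta\Sigma\gamma^{-1}=\Sigma$ for all $(\gamma,\delta)\in\Lambda$,
\item $\Sigma$ consists of a finite number $m$ of cosets $Nx$,
\item $xy^{-1}$ is not elliptic for any two distinct $x,y\in\Sigma$.
\end{enumerate}
Its \emph{density} is $\alpha=m/(g(F)-1)$.
\end{df}

The graphs $\{w=xz\}$, $x\in\Sigma$, are disjoint and form a locally finite, $\Lambda$-invariant family. Their image is therefore a smooth curve $D\subset X$, \'etale over both $B_i$ and of degree $m$ over $B_1$. Conversely, every curve in $X$ which is \'etale over both $B_i$ arises in this way, since each component of its preimage projects isomorphically to both factors $\HH$. We also call $(X,D)$ a packing. Writing $e$ for the Euler characteristic, we have
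\[\alpha=2|e(D)|/e(X).\]
Passing to a connected \'etale cover of $X$ changes neither $\Sigma$ nor $\alpha$.

Let $\psi:S\to X$ be a finite connected normal cover, unramified outside $D$. In suitable local coordinates on $S$, $B_1$ and $B_2$ it has the form
\begin{equation}\label{local}
(z,u)\longmapsto(z,z+u^r).
\end{equation}
So $S$ is smooth and both maps $f_i:S\to B_i$ are submersions. We call $\psi$ \emph{admissible} if its branch locus is all of $D$ and both $f_i$ have connected fibres. Every double \'etale Kodaira fibration is an admissible cover of $B_1\times B_2$.

\section{Invariants of the branched covers}

Let $\psi$ be as above, of degree $d$ and not \'etale. Let $R_j$ be the components of its reduced ramification curve and $r_j\geq2$ their ramification indices. The first two formulas below are those of \cite[\S3]{CR}.

\begin{prop}\label{formulas}
We have
\[c_2(S)=d\,e(X)+\sum_j(r_j-1)|e(R_j)|,\qquad
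c_1^2(S)-2c_2(S)=\sum_j\Bigl(r_j-\frac1{r_j}\Bigr)|e(R_j)| .\]
Consequently $\nu(S)\le\max_j\nu(\alpha,r_j)$, where
\[\nu(\alpha,r):=2+\frac{1-1/r^2}{2/\alpha+1-1/r}.\]
If every point over $D$ has ramification index $r$, then $\nu(S)=\nu(\alpha,r)$.
\end{prop}

\begin{proof}
The first formula follows from additivity of $e$. The normal bundle of $D$ is isomorphic to $T_D$, and $R_j\to D$ is \'etale. Hence $R_j^2=-|e(R_j)|/r_j$ and $\psi^*K_X\cdot R_j=2|e(R_j)|$. Squaring $K_S=\psi^*K_X+\sum(r_j-1)R_j$ and using $K_X^2=2e(X)$ gives the second formula. Finally
\[d\,e(X)=\frac2\alpha\,d\,|e(D)|\ge\frac2\alpha\sum_jr_j|e(R_j)|,\]
with equality if every point over $D$ is ramified.
\end{proof}

In particular $\nu(S)>2$, so neither $f_i$ is a holomorphic bundle. An admissible cover thus gives a double Kodaira fibration $S\to B_1\times B_2$.

\section{Tautological constructions}

We first recall the construction of \cite[\S4]{CR}, in a form which allows non-Galois covers.

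\begin{lem}\label{taut}
Let $(B_1\times B_2,D)$ be a packing. Choose a partition of $d$ for each of the $m$ points of $D$ on a fibre $F\cong B_2$, in such a way that the total branching is even and positive. Then there are an \'etale cover $B_1'\to B_1$ and a cover $S\to B_1'\times B_2$ of degree $d$, unramified outside the preimage of $D$, whose restriction to $F$ is connected and has the chosen ramification. The surface $S$ is a double \'etale Kodaira fibration.
\end{lem}

\begin{proof}
Send the loops around the $m$ points to permutations with the given cycle types. Their product is even, hence a commutator in the symmetric group \cite{Ore}. Use one handle of $F$ to cancel this commutator, and send the generators of a second handle to a $d$-cycle and the identity. This defines a subgroup $K'$ of index $d$ in $K=\pi_1(F\setminus D)$.

Let $K''\subset K'$ be characteristic of finite index in $K$. The group $\pi_1((B_1\times B_2)\setminus D)/K''$ is an extension of $\pi_1(B_1)$ by $K/K''$. In it, the centraliser of $K/K''$ has finite index and is a central extension of a surface group by a finite group $Z$. This extension splits over any subgroup whose index is divisible by $|Z|$. Let $\Pi$ be the image of such a splitting. The subgroup $(K'/K'')\times\Pi$ defines the required cover.

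Since $S\to B_2$ is a submersion, its Stein factorisation $S\to B_2'\to B_2$ has $B_2'\to B_2$ \'etale. Thus $S\to B_1'\times B_2'$ is double \'etale.
\end{proof}

To keep both bases we shrink $\Lambda$ towards a diagonal subgroup. Suppose that $\Lambda$ contains the graph $\Phi$ of an isomorphism $\Gamma_1\to\Gamma_2$. As $X$ is aspherical, $\Phi$ determines a homotopy class of maps $s:B_1\to X$, and we put $D\cdot\Phi=\deg s^*\sO_X(D)$.

\begin{prop}\label{nobase}
If $D\cdot\Phi$ is even, then $(X,D)$ has an admissible cover $S$ which is a double cover of an \'etale cover $X'$ of $X$, branched along the whole preimage of $D$. Its slope is $2+3\alpha/(8+2\alpha)$.
\end{prop}

\begin{proof}
We use the standard argument for goodness of group extensions in the sense of Serre. We have $\Lambda=N\rtimes\Phi$. Put $N_0=N$, let $N_{k+1}$ be generated by the squares in $N_k$, and let $\Lambda_k=N_k\rtimes\Phi$. The restriction
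\[H^q(N_k,\F_2)\to H^q(N_{k+1},\F_2)\]
vanishes for $q=1$ by definition, and for $q=2$ because the index is even. By naturality of the Hochschild--Serre spectral sequence, restriction sends $H^2(\Lambda_0,\F_2)$ into the first step of the filtration of $H^2(\Lambda_1,\F_2)$, and sends this into the second step for $\Lambda_2$. So the class of $D$ in $H^2(\Lambda_2,\F_2)$ is inflated from the quotient $\Phi$. It vanishes on the subgroup $\Phi$ by hypothesis, hence it is zero.

Let $X'=\Lambda_2\backslash(\HH\times\HH)$ and let $D'$ be the preimage of $D$. The integral class of $D'$ is divisible by $2$. By the Lefschetz $(1,1)$-theorem and the divisibility of $\operatorname{Pic}^0(X')$, the bundle $\sO(D')$ is a square. Let $S\to X'$ be the resulting double cover.

Since $\Lambda_2\supset\Phi$ surjects onto both $\Gamma_i$, the fibres of both maps $X'\to B_i$ are connected. They all meet $D'$, so their preimages in $S$ are connected. The slope is $\nu(\alpha,2)$.
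\end{proof}

\section{Slopes of double Kodaira fibrations}

\subsection{A packing of density five}

The example of \cite{CR} has density $3$. A non-compact model for density $5$ is the locus of products of elliptic curves on a Hilbert modular surface, whose Euler characteristic is $-5/2$ times that of the surface (see \cite{Ba}). It suggests looking at Hecke correspondences on compact Shimura curves.

Put $\beta_n=2\cos(2^{n+1}\pi/9)$, with $n$ taken modulo $3$. These are the roots of $t^3-3t+1$:
\[\beta_0=1.532\dots,\qquad\beta_1=0.347\dots,\qquad\beta_2=-1.879\dots\]
The ring of integers $\oo$ of $E=\Q(\beta_0)$ has basis $1,\beta_0,\beta_1$, and the prime $2$ is inert. The element $\eps=1+\beta_0$ satisfies $\eps^3-3\eps^2+3=0$, so $\pp=(\eps)$ is prime and $\pp^3=(3)$. From $\beta_{n+1}=\beta_n^2-2$ we get
\begin{equation}\label{beta}
\beta_n\equiv-1+\eps+n\eps^2\pmod{\pp^3}.
\end{equation}

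\begin{lem}\label{small}
Let $t\in\oo$.
\begin{enumerate}
\item If all conjugates of $t$ lie in $(-\sqrt8,\sqrt8)$, then $t\not\equiv\pm(1+\eps)\bmod\pp^2$.
\item If they all lie in $(-2,2)$, then $t\not\equiv\pm\eps\bmod\pp^2$, and $t\equiv2\bmod\pp^2$ only for $t=-1$.
\item If they all lie in $(0,8)$, then $t\notin\pp^4$ and $t\not\equiv-\eps^2\bmod\pp^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $t=a+z$ with $z=p\beta_0+q\beta_1$ and $a,p,q\in\Z$. The conjugates of $z$ have sum $0$ and sum of squares $6Q$, where $Q=p^2-pq+q^2$. If they lie in an open interval of length $w$, it follows that $Q<w^2/9$. The form $Q$ takes neither the value $2$ nor the value $6$. It equals $1$ exactly for $z=\pm\beta_n$. It equals $3$ exactly for $z=\pm\zeta_n$, where $\zeta_n=\beta_{n+1}-\beta_n$ has conjugates $-1.18\dots$, $-2.22\dots$, $3.41\dots$

In (1) we have $Q\le3$, and the numerical values leave only
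\[t\in\{0,\ \pm1,\ \pm2,\ \pm\beta_n,\ \pm(1+\beta_n)\}.\]
In (2) only $0,\pm1,\pm\beta_n$ remain. Both claims now follow from \eqref{beta}.

In (3) we may assume $t\in\pp^2$. By \eqref{beta}, $3$ then divides $a$ and $p+q$, hence also $Q$. As $Q\le7$, we get $Q\in\{0,3\}$, which leaves $t\in\{3,6,3+\zeta_n\}$. The first two have $\pp$-adic valuation $3$, while $3+\zeta_n\equiv\eps^2\bmod\pp^3$.
\end{proof}

Let $A$ be the quaternion algebra over $E$ ramified exactly at the two real places other than the inclusion $E\subset\R$. Let $\tr$, $\nr$ and $x\mapsto\bar x$ be its reduced trace, reduced norm and conjugation. Fix an isomorphism $A\otimes_E\R\cong M_2(\R)$ and a maximal order $\sM$, and let $\sM^1\subset\sM$ be the group of elements of norm one. We use two classical facts.
\begin{itemize}
\item The Fuchsian group $\sM^1/\{\pm1\}$ is the triangle group $(2,3,9)$ \cite{Ta}.
\item If $n\in\oo$ is positive at the two ramified places, then the elements of $\sM$ of norm $n$ are dense among the elements of determinant $n$ in the profinite completion $\widehat\sM\cong M_2(\widehat\oo)$. This is the norm theorem combined with strong approximation \cite[Chapters 14 and 28]{Vo}. We refer to it as \emph{approximation}.
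\end{itemize}

We identify $\sM/\pp^2\sM\cong M_2(\F_3[\eps]/\eps^2)$ with the algebra of Hamilton quaternions over $\F_3[\eps]/\eps^2$, with basis $1,\bi,\bj,\bk$. Let $\Delta\subset\sM^1$ consist of the elements congruent to $1$ modulo $\pp$. Writing $\gamma\equiv1+\eps v(\gamma)\bmod\pp^2$ defines a homomorphism
\[v=v_1\bi+v_2\bj+v_3\bk:\ \Delta\to\F_3\bi+\F_3\bj+\F_3\bk,\]
which is onto by approximation. Put $W=\F_3\bj+\F_3\bk$ and
\[\Gamma=v^{-1}(W),\qquad N=v^{-1}(\F_3\bj),\qquad
\Lambda=\{(\gamma,\delta)\in\Gamma\times\Gamma: v_2(\gamma)=v_3(\delta)\}.\]

\begin{lem}\label{curve}
The group $\Gamma$ acts freely on $\HH$, and $\Gamma\backslash\HH$ is the curve $B$ of Theorem A. The quotient $\Delta\backslash\HH$ is rational.
\end{lem}

\begin{proof}
The norm form is anisotropic on $W$. So for $\gamma\in\Gamma$ the $\pp$-adic valuation of $\nr(\gamma-1)=2-\tr\gamma$ is either $2$ or at least $4$. If $\gamma$ is elliptic, all conjugates of $\tr\gamma$ lie in $(-2,2)$, since $A$ is definite at the other two real places. Lemma \ref{small}(2) then gives $2-\tr\gamma=3$, which has valuation $3$, a contradiction.

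The quotient of the triangle group by $\Delta$ is $\PSL_2(\F_3)\cong A_4$, in which the three generators must have orders $2,3,3$. Hence $\Delta\backslash\HH$ is $\PP^1$, with four cone points of order $3$ at the vertices of a regular tetrahedron. The curve $\Gamma\backslash\HH$ is a cyclic triple cover branched at these points, so it has an equation
\[t^3=(s-1)(s-\lambda)/s,\qquad \lambda^2-\lambda+1=0.\]
Solving for $s$ gives $y^2=t^6+2(1+\lambda)t^3-\lambda$. The rescaling $t^3=(1+\lambda)x^3/3$ turns the right side into $\frac\lambda3(x^6+6x^3-3)$.
\end{proof}

Thus $X=\Lambda\backslash(\HH\times\HH)$ is an \'etale triple cover of $B\times B$. It has $B_1=B_2=B$, and its fibre $F=N\backslash\HH$ has genus $4$. The element $u=1+\eps+(1-\eps)\bi$ of $\sM/\pp^2\sM$ has norm $2$. Writing $[x]$ for the class of $x$ modulo $\pp^2$, we define
\begin{align*}
\Sigma_0&=\{x\in\sM:\ \nr x=1,\ [x]\in1+\eps W\}=\Gamma,\\
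\Sigma_1&=\{x\in\sM:\ \nr x=2,\ [x]\in(1+\eps\F_3\bj)\,u\},\\
\Sigma_2&=\{x\in\sM:\ \nr x=1,\ [x]\in\bi-\eps+\eps W\}.
\end{align*}
Their union injects into $\PSL_2(\R)$, because $2$ is not a square in $E$ and no two of the residues $1$, $1+\bi$, $\bi$ modulo $\pp$ are opposite.

\begin{prop}\label{five}
The sets $\Sigma_0,\Sigma_1,\Sigma_2$ are $\Lambda$-invariant and consist of $3,9,3$ cosets of $N$ respectively. Their union is a packing of density $5$.
\end{prop}

\begin{proof}
\emph{Invariance.} The sets $\Sigma_0$ and $\Sigma_2$ are stable under $\Gamma$ on both sides. Conjugation by $1+\bi$ sends $\bj$ to $\bk$ and $\bk$ to $-\bj$. So if $[x]=(1+\eps c\bj)u$ and $\gamma,\delta\in\Gamma$, then
\[[\delta x\gamma^{-1}]=\bigl(1+\eps(c+v_2(\delta)+v_3(\gamma))\bj+\eps(v_3(\delta)-v_2(\gamma))\bk\bigr)u.\]
The $\bk$-term vanishes for $(\gamma,\delta)\in\Lambda$.

\emph{Counting.} Each of $\Sigma_0,\Sigma_2$ is one coset of $\Gamma$, hence three cosets of $N$. An element of norm $2$ reduces modulo $2$ to a matrix of rank one over $\F_8$. Two such elements $x,y$ satisfy $xy^{-1}=x\bar y/2\in\sM^1$ if and only if these matrices have the same kernel. By approximation all nine kernels occur, and each of the nine cosets $\sM^1x$ meets $\Sigma_1$. By the definition of $\Sigma_1$, each intersection is a single coset of $N$.

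\emph{Disjointness.} Suppose that $xy^{-1}$ is elliptic and put $t=\tr(x\bar y)$. Then $t^2<4\nr(x)\nr(y)$ at all three real places. Modulo $\pp^2$, $t$ is twice the standard scalar product of $[x]$ and $[y]$. The components in $\eps W$ do not contribute to this product. Up to exchanging $x$ and $y$ there are four cases.
\begin{enumerate}
\item[(a)] Both lie in $\Sigma_0$, or both in $\Sigma_2$. Then $xy^{-1}\in\Gamma$, contrary to Lemma \ref{curve}.
\item[(b)] $x\in\Sigma_0$ and $y\in\Sigma_2$. Then $t\equiv-2\eps\equiv\eps$, contrary to Lemma \ref{small}(2).
\item[(c)] $x\in\Sigma_0\cup\Sigma_2$ and $y\in\Sigma_1$. The scalar products of $u$ with $1$ and with $\bi-\eps$ are both $1+\eps$. So $t\equiv-(1+\eps)$, contrary to Lemma \ref{small}(1).
\item[(d)] $x,y\in\Sigma_1$. All conjugates of $\nr(x-y)=4-t$ lie in $(0,8)$. On the other hand $x-y=\eps z$ with $z\equiv c\bj(1+\bi)\bmod\pp$ for some $c\in\F_3$. If $c=0$, then $\nr(x-y)\in\pp^4$. Otherwise $\nr(x-y)\equiv-\eps^2\bmod\pp^3$. Both contradict Lemma \ref{small}(3).
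\end{enumerate}
The density is $15/(4-1)=5$.
\end{proof}

We write $P=P_0\sqcup P_1\sqcup P_2\subset X$ for the corresponding curves.

\subsection{Both bases of genus two}\label{two}

We need a subgroup $\Phi$ as in Proposition \ref{nobase}. The unit $\beta_2$ is negative, its other two conjugates are positive, and $\beta_2\equiv\nr(1+\bi)\bmod\pp$. By approximation the set
\[H=\{h\in\sM:\ \nr h=\beta_2,\ h\equiv1+\bi\bmod\pp\}\]
is non-empty, and it is a coset of $\Delta$. Each $h\in H$ normalises $\Gamma$, and $v_3(h\gamma h^{-1})=v_2(\gamma)$. Hence
\[\Phi_h=\{(\gamma,h\gamma h^{-1}):\gamma\in\Gamma\}\subset\Lambda .\]

\begin{lem}\label{parity}
Let $I\subset\{0,1,2\}$ and $P_I=\bigcup_{a\in I}P_a$. Then $P_I\cdot\Phi_h$ is even for some $h\in H$.
\end{lem}

\begin{proof}
As $h$ has negative determinant, $z\mapsto(z,h\bar z)$ defines a section $s_h:B\to X$, which represents $\Phi_h$. It depends only on $Nh$, so there are nine such sections. Together they form the preimage of the graphs of three antiholomorphic automorphisms $\phi,\tau\phi,\tau^2\phi$ of $B$, where $\tau$ generates $\Delta/\Gamma$.

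Since $B/\langle\tau\rangle$ is rational, $1+\tau+\tau^2=0$ on $H_1(B,\Z)$. The sum of the three graphs is therefore homologous to $3[B\times\mathrm{pt}]-3[\mathrm{pt}\times B]$. The two projections $P_I\to B$ are \'etale, so they have the same degree. It follows that the nine numbers $P_I\cdot\Phi_h$ add up to $0$, and they cannot all be odd.
\end{proof}

\begin{proof}[Proof of Theorem A, except for rigidity]
There is a rational $\alpha\in(0,5]$ with $\nu=2+3\alpha/(8+2\alpha)$. Write
\[\alpha=\theta_0+3\theta_1+\theta_2,\qquad\theta_a\in\Q\cap(0,1],\quad\theta_a\ne1/2 .\]
One can take all $\theta_a=\alpha/5$, except for $\alpha=5/2$, where $(1/4,2/3,1/4)$ will do. Let $I=\{a:\theta_a>1/2\}$, and choose $h$ and $\Phi=\Phi_h$ as in Lemma \ref{parity}.

By Dirichlet's theorem there is a prime $\ell\equiv1\bmod9$ such that the numbers
\[k_a=(\ell-1)\min(\theta_a,1-\theta_a)\]
are even integers and satisfy $k_a+1\le(\ell-3)/2$. Let $\mathfrak l$ be a prime of $E$ above $\ell$. Its residue field is $\F_\ell$. Reduction modulo $\mathfrak l$ maps $N$ onto $\SL_2(\F_\ell)$ by approximation, and we call the kernel $N_\ell$. Put $\Lambda_\ell=N_\ell\rtimes\Phi$ and let $X_\ell\to X$ be the corresponding cover. Both its base curves are still $B$.

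An element $(\gamma,nh\gamma h^{-1})$ of $\Lambda_\ell$, where $n\in N_\ell$, replaces $xh^{-1}$ by
\[n\,(h\gamma h^{-1})(xh^{-1})(h\gamma h^{-1})^{-1}.\]
Hence for $t\in\F_\ell$ the set $\{x\in\Sigma_a:\tr(xh^{-1})\equiv t\bmod\mathfrak l\}$ is $\Lambda_\ell$-invariant. It defines a curve $P_{a,t}\subset X_\ell$.

As $x$ runs through a coset of $N$ in $\Sigma_a$, taken modulo $N_\ell$, the reduction of $xh^{-1}$ runs exactly once through the $\ell(\ell^2-1)$ matrices of a fixed determinant $d_a\neq0$. Call $t$ \emph{split} if $T^2-tT+d_a$ has two distinct roots in $\F_\ell$. There are at least $(\ell-3)/2$ split values, and each is the trace of exactly $\ell(\ell+1)$ of these matrices. So each split value accounts for the fraction $1/(\ell-1)$ of every coset of $N$ in $\Sigma_a$.

Among any $k_a+1$ integers there are $k_a/2$ disjoint pairs of integers of equal parity. We can therefore choose a set $T_a$ of $k_a$ split values such that $\sum_{t\in T_a}P_{a,t}\cdot\Phi$ is even. Define
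\[D=\bigcup_{a\notin I}\ \bigcup_{t\in T_a}P_{a,t}\ \ \cup\ \ \bigcup_{a\in I}\ \bigcup_{t\notin T_a}P_{a,t}.\]
Then $D\cdot\Phi\equiv P_I\cdot\Phi\equiv0\bmod2$. The packing $\Sigma$ of $D$ contains the fraction $\theta_a$ of every coset of $N$ in $\Sigma_a$, so its density is $(3\theta_0+9\theta_1+3\theta_2)/3=\alpha$.

Proposition \ref{nobase}, applied to $(X_\ell,D)$, gives a double Kodaira fibration $S\to B\times B$ of slope $\nu$. As all $\theta_a$ are positive, $D$ maps onto $P$. So the branch curve is the image of $P$ in $B\times B$, whatever $\nu$ is. Pulling back $f_1$ along a connected \'etale cover of $B$ of degree $b-1$ gives base genus $b$ and the same slope. Rigidity is proved in Corollary \ref{rigid}.
\end{proof}

\subsection{Prescribing the fibre genus}

The reason we can do so is the coincidence $\nu(5,2)=\nu(5,3)=17/6$, which allows us to mix the ramification indices $2$ and $3$ freely.

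\begin{proof}[Proof of Theorem B]
The group $\Lambda$ contains $(\Gamma\cap\ker v_2)\times N$. So Proposition \ref{five} gives a packing with $m=15$ on a product of two curves of genus $4$. Apply Lemma \ref{taut} to fifteen partitions of $d$ whose parts all equal $2$ or $3$. Let $k_r$ be the total number of parts equal to $r$. Then $2k_2+3k_3=15d$, and the fibre genus satisfies
\[2g-2=6d+k_2+2k_3=\tfrac95k_2+\tfrac{16}5k_3 .\]
By Proposition \ref{formulas},
\[\nu(S)-2=\frac{\frac32k_2+\frac83k_3}{\frac95k_2+\frac{16}5k_3}=\frac56 .\]

We also have $2g-2=21d-k_2-k_3$, and each partition may have any number of parts between $d/3$ and $d/2$. The parity condition of Lemma \ref{taut} just says that $21d-k_2-k_3$ is even. So $2g-2$ can be any even number in
\[J_d=\bigl[\,21d-15\lfloor d/2\rfloor,\ 21d-15\lceil d/3\rceil\,\bigr].\]
Here $J_3=\{48\}$ gives $g=25$. For $d=11,\dots,17$ the intervals are
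\[[156,171],\ [162,192],\ [183,198],\ [189,219],\ [210,240],\ [216,246],\ [237,267].\]
Increasing $d$ by $6$ adds $81$ to the left end and $96$ to the right end. Hence consecutive intervals overlap for all $d\ge11$, and every $g\ge79$ occurs. These surfaces are rigid by Theorem C, proved below.

For smaller slopes let $b$ be the genus of the base. Make a connected base change of degree $k\ge2$ with $2j$ simple branch points, which is possible for every $j\ge0$. The square of the relative canonical class, $c_1^2-2c_2$, is multiplied by $k$. So the new slope is
\[2+\frac56\cdot\frac{k(b-1)}{k(b-1)+j},\]
and this takes every rational value in $(2,17/6]$.
\end{proof}

\section{The moduli space}

For a packing $\Sigma$, let $G(\Sigma)\subset\PSL_2(\R)$ be generated by the elements $xy^{-1}$ with $x,y\in\Sigma$. It contains $N$. Let $Q(\Sigma)$ be the space of holomorphic quadratic differentials on $\HH$ invariant under $G(\Sigma)$.

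\begin{lem}\label{discrete}
If $Q(\Sigma)\ne0$, then $N$ has finite index in $G(\Sigma)$.
\end{lem}

\begin{proof}
A non-zero $q\in Q(\Sigma)$ descends to the compact curve $F$, where it has zeros. Its zero set in $\HH$ is thus infinite, closed and discrete. Since $G(\Sigma)$ preserves this set, it is a discrete group, and it contains the cocompact group $N$.
\end{proof}

The principle that deformations of such surfaces come from deformations of their branch data goes back to Kas \cite{Kas}; see also \cite[\S6]{CR}. We need the following infinitesimal form of it.

\begin{prop}\label{defo}
If $S$ is an admissible cover of a packing $\Sigma$, then $h^1(S,T_S)\le\dim Q(\Sigma)$.
\end{prop}

\begin{proof}
Consider the sequence
\[0\to T_S\to\psi^*T_X=f_1^*T_{B_1}\oplus f_2^*T_{B_2}\to\sN\to0 .\]
By \eqref{local}, $\sN$ is the pullback of the normal bundle of $D$ to the divisor $\sum(r_j-1)R_j$. It has a filtration with quotients $\sO_{R_j}(kR_j)$, $2\le k\le r_j$. These have negative degree, so $H^0(\sN)=0$ and
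\[H^1(T_S)=\ker\bigl(H^1(\psi^*T_X)\to H^1(\sN)\bigr).\]

By Fujita's theorem \cite{Fu}, $f_{i*}\omega_{S/B_i}$ has no quotient line bundle of negative degree. Hence
\[H^0(T_{B_i}\otimes R^1f_{i*}\sO_S)=\Hom(f_{i*}\omega_{S/B_i},T_{B_i})=0.\]
As the fibres are connected, the Leray spectral sequence gives $H^1(f_i^*T_{B_i})=H^1(B_i,T_{B_i})$.

An element of $H^1(T_S)$ is therefore a pair $(\xi_1,\xi_2)$ with $\xi_i\in H^1(T_{B_i})$. On $R_j$ the bundles $f_1^*T_{B_1}$, $f_2^*T_{B_2}$ and $\sN$ are all identified with $T_{R_j}$, and the map to $\sN$ becomes the difference. So $\xi_1$ and $\xi_2$ have the same pullback to each $R_j$.

Represent $\xi_i$ by the harmonic Beltrami differential $\bar q_i/\rho$, where $\rho$ is the hyperbolic metric and $q_i$ is a holomorphic quadratic differential. Harmonic representatives are compatible with \'etale pullback, and each component of $D$ is covered by some $R_j$. So on $\HH$ we have $q_1=x^*q_2$ for all $x\in\Sigma$. Thus $q_2$ lies in $Q(\Sigma)$ and determines $q_1$.
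\end{proof}

\begin{cor}\label{rigid}
The surfaces constructed in Section \ref{two} are rigid.
\end{cor}

\begin{proof}
Each of them, including the pullbacks to base genus $b$, is a double cover of an \'etale cover of $X_\ell$, branched along the whole preimage of $D$. It is therefore an admissible cover for the set $\Sigma$ of Section \ref{two}, and it suffices to show that $Q(\Sigma)=0$.

Suppose not. By Lemma \ref{discrete}, every element of $G(\Sigma)$ has a positive power in $N_\ell\subset\sM^1$. If $z\in A$ represents such an element, the ratio of its eigenvalues is then an algebraic unit. So $\tr(z)^2/\nr(z)\in\oo$.

Since $\Sigma$ meets both $\Sigma_0$ and $\Sigma_1$, some $z\in\sM$ of norm $2$ represents an element of $G(\Sigma)$. Hence $\tr(nz)\in2\oo$ for all $n\in N_\ell$. By approximation $N_\ell$ maps onto $\SL_2(\F_8)$, which spans $M_2(\F_8)$. Thus $z\in2\sM$, contradicting $\nr z=2$.
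\end{proof}

This completes the proof of Theorem A. For Theorem C we use a positivity argument in the style of Delsarte's bound for codes.

\begin{lem}\label{trace}
Let $C$ be a curve of genus $b\ge2$, let $G\subset\Aut(C)$ be a subgroup, and let $\sS\subset G$ be a non-empty set of automorphisms with disjoint graphs. For every $G$-linearised line bundle $L$ of degree greater than $2b-2$,
\[|\sS|\cdot\dim H^0(C,L)^G\le\deg L+1-b .\]
\end{lem}

\begin{proof}
Give $V=H^0(C,L)$ an invariant Hermitian product, and let $T=\sum_{s\in\sS}s$ act on it. For $s\ne s'$ the automorphism $s^{-1}s'$ has no fixed point. As $H^1(L)=0$, its trace on $V$ is zero by the holomorphic Lefschetz formula. Hence $\tr(T^*T)=|\sS|\dim V$. But $T^*T$ is positive semidefinite and acts on $V^G$ as the scalar $|\sS|^2$, so $\tr(T^*T)\ge|\sS|^2\dim V^G$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\Sigma$ be the packing of the branch curve and $\alpha$ its density. By Proposition \ref{defo}, $\dim Q(\Sigma)\ge\mu\ge1$. By Lemma \ref{discrete} there is a subgroup $N'\subset N$ which is normal and of finite index in $G(\Sigma)$. Put $C=N'\backslash\HH$ and $G=G(\Sigma)/N'$, and fix $y\in\Sigma$. The image of $\Sigma y^{-1}$ in $G$ consists of $m[N:N']=\alpha(g(C)-1)$ automorphisms with disjoint graphs. Lemma \ref{trace} for $L=\omega_C^{2}$ now gives
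\begin{equation}\label{three}
\alpha\mu\le3 .
\end{equation}
Since $\nu(\alpha,r)$ increases with $\alpha$, Proposition \ref{formulas} yields $\nu(S)\le\max_r\nu(3/\mu,r)$, which is the first bound. The second holds because $\nu(3,r)\le8/3$ is equivalent to $(1/r-1/3)^2\ge0$.

Now let $k\ge1$ and let $r$ maximise $\nu(1/k,r)$. The diagonal of a curve $C$ of genus $k+1$ is a packing of density $1/k$. Lemma \ref{taut}, applied to the partition $(r,r)$, gives a double \'etale Kodaira fibration $S$ of slope $\nu(1/k,r)$. All points over the diagonal are ramified, so the branch curve of $S$ still has density $1/k$, and $\mu\le3k$ by \eqref{three}.

The same topological cover can be formed for every complex structure on $C$. This gives a deformation of $S$ over the Teichm\"uller space of $C$. Its Kodaira--Spencer map is injective, because its composite with $H^1(T_S)\to H^1(T_{B_1'})$ is the pullback along the \'etale map $B_1'\to C$. Hence $\mu=3k$, and the bound is attained.
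\end{proof}

\begin{cor}\label{four}
Let $C$ be a curve of genus $b\ge2$ with more than $3(b-1)$ automorphisms whose graphs are disjoint. Then $C\to C/\Aut(C)$ is a triangle cover of type $(2,3,7)$, $(2,3,8)$, $(2,4,5)$ or $(3,3,4)$.
\end{cor}

\begin{proof}
Let $\sS$ be the set of these automorphisms and let $O\subset C$ be any orbit of $\Aut(C)$. Disjointness gives $|O|\ge|\sS|>2b-2$. The bundle $\sO_C(O)$ has a non-zero invariant section, so Lemma \ref{trace} gives $|O|\ge|\sS|+b-1>4(b-1)$. Let $\chi$ be the orbifold Euler characteristic of the quotient and $n$ the largest order of a stabiliser. By Hurwitz' formula the last inequality means $n|\chi|<1/2$, and this holds only for the four types listed.
\end{proof}

\end{document}
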